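\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fix}{fix}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title[The sharp gap on Anosov surface covers]{The sharp spectral gap for Pollicott--Ruelle resonances on random coverings of Anosov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

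\begin{document}

\begin{abstract}
Let $M$ be a closed oriented Anosov surface and let $\delta_0=\frac12\Pr(-2\psi^u)$. Moy proved that a random cover of large degree $n$ has no new Pollicott--Ruelle resonance in a fixed compact subset of $\{\Re z>\delta_0\}$. We show that for almost every Anosov metric, the supremum of the real parts of all new resonances converges to $\delta_0$ in probability.

For every Anosov metric, we enlarge the compact set to $\{\Re z\ge\delta_0+n^{-b},\ |\Im z|\le n^b\}$, we prove the resonance-free half-plane conjectured by Moy, and we find new resonances within $n^{-b}$ of any given point of the line $\Re z=\delta_0$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $(M,g)$ be a smooth closed connected oriented surface whose geodesic flow $\varphi_t$ is Anosov. Let $X$ be the generator of the flow and $\Gamma=\pi_1(M)$. The decay of correlations of $\varphi_t$ is governed by the \emph{Pollicott--Ruelle resonances}, the poles of the meromorphic continuation of $(X+z)^{-1}$ from $\{\Re z>0\}$. Two numbers are relevant to their location:
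\[\gamma_0=\lim_{t\to\infty}\frac1t\inf_{v\in SM}\log\|d\varphi_t|_{E_u(v)}\|,\qquad \delta_0=\tfrac12\Pr(-2\psi^u).\]
Here $\psi^u$ is the unstable Jacobian and $\Pr$ is the topological pressure. One has $-\gamma_0<\delta_0\le-\gamma_0/2$. The second inequality is strict in nonconstant negative curvature \cite[Appendix A]{Moy}.

There are finitely many resonances with $\Re z>-\gamma_0/2+\eps$ \cite{Tsu10,NZ}. A conjecture going back to Dolgopyat--Pollicott \cite{DP} and Faure--Weich \cite{FW} predicts that the true threshold is $\delta_0$.

For a finite-dimensional unitary representation $\rho$ of $\Gamma$, let $\Res(\rho)\subset\{\Re z\le0\}$ be the set of resonances of $X$ acting on the associated flat bundle over $SM$. Choose $\phi_n\in\operatorname{Hom}(\Gamma,S_n)$ uniformly at random. It defines a cover $M_n\to M$ of degree $n$ and a representation $\rho_n=\operatorname{std}_{n-1}\circ\phi_n$ of dimension $n-1$. The \emph{new} resonances of $M_n$, those with larger multiplicity than on $M$, are the elements of $\Res(\rho_n)$. We write \emph{a.a.s.} for ``with probability tending to $1$ as $n\to\infty$''.

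\begin{thm}[Moy {\cite[Theorem 1.7]{Moy}}]\label{thm:moy}
For every compact set $\mathcal K\subset\{\Re z>\delta_0\}$, a.a.s.\ $M_n$ has no new resonance in $\mathcal K$.
\end{thm}

The spectral gap for new resonances is measured by
\[\beta_n:=\sup\{\Re z: z\in\Res(\rho_n)\}.\]
Theorem \ref{thm:moy} bounds $\beta_n$ in neither direction. It does not see large imaginary parts, and it produces no resonance. This paper addresses both points.

\subsection{Main results}
We first say what ``almost every metric'' means. Fix an auxiliary metric on $M$. For $j\ge1$ choose a maximal $2^{-j}$-separated set $\{p_{j,i}\}_i$. Choose $\chi_{j,i}\in C^\infty(M,[0,1])$ equal to $1$ on $B(p_{j,i},2\cdot2^{-j})$, supported in $B(p_{j,i},3\cdot 2^{-j})$, and with $\|\chi_{j,i}\|_{C^k}\le C_k2^{jk}$. Let $\omega_{j,i}$ be independent random variables with a common smooth density, supported in $[-1,1]$ and positive at $0$. Set
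\begin{equation}\label{eq:F}
F_\omega=\sum_{j\ge1}2^{-j^2}\sum_i\omega_{j,i}\chi_{j,i}\in C^\infty(M).
\end{equation}

\begin{defi}
A property holds for \emph{almost every Anosov metric} if, for every smooth metric $g_0$, almost surely $e^{2F_\omega}g_0$ either has the property or is not Anosov.
\end{defi}

This is prevalence in the sense of \cite{HSY}, within each conformal class. In particular such a property holds on a $C^\infty$-dense set of Anosov metrics.

\begin{thm}\label{thm:main}
For almost every Anosov metric on $M$, the following holds.
\begin{enumerate}
\item $\beta_n\to\delta_0$ in probability. In particular, for every $\eps>0$, a.a.s.\ $M_n$ has no new resonance in the half-plane $\{\Re z\ge\delta_0+\eps\}$.
\item For every $\eps>0$, the surface $M$ and each of its finite covers have finitely many resonances in $\{\Re z\ge\delta_0+\eps\}$.
\end{enumerate}
\end{thm}

The metric in (1) is fixed before $n\to\infty$. Item (2) is the upper bound in the conjecture of \cite{DP,FW}, for almost every metric. The next three theorems hold for \emph{every} Anosov metric.

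\begin{thm}\label{thm:box}
There is $C>0$ such that for all $n,R\ge2$, with probability at least $1-R^C/n$, the cover $M_n$ has no new resonance in
\[\{\Re z\ge\delta_0+R^{-1},\ |\Im z|\le R\}.\]
\end{thm}

One may take $R=n^b$ with $b<1/C$. The question of a polynomial rate is raised in \cite[\S1.6]{Moy}.

\begin{thm}\label{thm:high}
For every $\eps>0$ there is $C_\eps$ such that no finite-dimensional unitary representation of $\Gamma$ has a resonance in $\{\Re z\ge-\gamma_0/2+\eps,\ |\Im z|\ge C_\eps\}$.
\end{thm}

This is \cite[Conjecture 1.14]{Moy} for bundles pulled back from a surface. Together with Theorem \ref{thm:box}, it proves \cite[Conjecture 1.13]{Moy}:

\begin{cor}
For every $\eps>0$, a.a.s.\ $\beta_n\le-\gamma_0/2+\eps$.
\end{cor}

The last result shows that $\delta_0$ is optimal in Theorem \ref{thm:moy}, at every height. In \cite[\S5.7]{Moy}, optimality is obtained only for resonance-free half-planes that come with uniform resolvent bounds.

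\begin{thm}\label{thm:opt}
There is $b>0$ such that for every $t\in\mathbb R$, a.a.s.\ $M_n$ has a new resonance within distance $n^{-b}$ of $\delta_0+it$.
\end{thm}

\begin{rem}
We do not prove Theorem \ref{thm:main} for every metric. For a prescribed metric, we have not excluded new resonances with $\delta_0+\eps\le\Re z\le-\gamma_0/2+\eps$ and $|\Im z|>n^b$. To do so, one would have to improve the essential gap of \cite{Tsu10,NZ} for individual flat bundles over that surface.
\end{rem}

\subsection{Related works}
\subsubsection{Random covers}
As in \cite{Moy}, we rely on the strong convergence theorem of Magee, Puder and van Handel \cite{MPvH}, proved by the polynomial method of \cite{CGTV}. For the Laplacian in constant curvature, Hide, Macera and Thomas \cite{HMT} deduced a gap with polynomial rate. Kim and Tao \cite{KT} extended the method to higher moments and obtained a Weyl law with polynomial error. Their results give versions of Theorems \ref{thm:box} and \ref{thm:opt} for hyperbolic surfaces. In variable curvature the problem is not self-adjoint, and convergence of normalized traces does not produce resonances.

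For Schottky surfaces, Magee and Naud \cite{MN} proved a uniform high frequency gap. Calder\'on, Magee and Naud \cite{CMN} proved an analogue of Theorem \ref{thm:moy}, and we follow them in using a Haagerup-type inequality. Limits in law of characteristic polynomials, which we use in \S\ref{sec:opt}, appear for random matrices in \cite{BCG,CLZ}.

\subsubsection{Essential gaps}
The regularity theorem of Hurder and Katok \cite{HK} was applied to resonances in \cite{FG,CG}. The proof of Theorem \ref{thm:high} is an almost orthogonality argument in the spirit of Tsujii \cite{Tsu08}. Random perturbations were used to create cancellations for expanding semiflows and skew products in \cite{Tsu08,Gos}, and for eigenfunctions in \cite{IV}.

\subsection{Overview of the proof}
\subsubsection*{Step 1. Reduction to the boundary}
In a half-plane containing the line $\Re z=\delta_0$, resonances are detected by a transfer operator on $\partial\Gamma$. For $|\Im z|\le R$ we reduce this operator to a matrix of size $R^C$ over a group algebra (\S\ref{sec:red}). The polynomial method then gives Theorem \ref{thm:box} (\S\ref{sec:prob}).

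\subsubsection*{Step 2. High frequencies}
At scale $|\Im z|^{-1}$ the branches of the transfer operator are almost orthogonal, whatever $\rho$ is. This gives Theorem \ref{thm:high} (\S\ref{sec:high}).

\subsubsection*{Step 3. Random metrics}
At frequency $\xi$ we need square-root cancellation among closed geodesics of length $K\log\xi$, with $K$ arbitrarily large. A smooth perturbation has only $\xi^{o(1)}$ effective parameters, far fewer than there are geodesics. This is nevertheless enough, because each geodesic stays correlated with only $\xi^{o(1)}$ others. The estimate loses a power of $\dim\rho$, which is harmless for $\xi\ge n^b$. This is exactly the range left by Step 1 (\S\ref{sec:main}).

\subsubsection*{Step 4. Existence of resonances}
Near $\Re z=\delta_0$, the logarithm of the twisted determinant fluctuates at all scales down to a power of $1/n$. A zero-free disc would force it to be nearly constant at those scales (\S\ref{sec:opt}).

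\subsection*{Notations}
The positive constants $c,C$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $(M,g)$ and on fixed exponents. They never depend on $\rho$, $n$ or $z$. The word length on $\Gamma$ is $|\gamma|$, and $\lambda$ is the regular representation. For $\gamma\ne e$, let $\ell(\gamma)$ and $\Lambda(\gamma)>1$ be the length and the unstable multiplier of the corresponding closed geodesic. We set
\[W_z(\gamma)=e^{-z\ell(\gamma)}\Lambda(\gamma)^{-1}.\]

\section{Geometric preliminaries}

The number $\gamma_0$ is the minimum of $\int\psi^u$ over invariant probability measures. Since $\Pr(-\psi^u)=0$, we get $2\delta_0\le-\gamma_0$. The variational principle gives $2\delta_0\ge-2\gamma_0$. Equality would produce an equilibrium state of zero entropy for a H\"older potential, which is impossible. We fix
\[s_*\in(-\gamma_0,\delta_0),\qquad \alpha\in(0,1)\ \text{ with }\ \alpha\gamma_0+s_*>0.\]
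The exponent $\alpha$ may be taken as close to $1$ as we wish.

\subsection{The boundary at infinity}
The forward endpoint map $\mathfrak e:S\widetilde M\to\partial\Gamma$ is a homeomorphism on each fiber. Its level sets are the weak stable leaves, which are transverse to the fibers \cite{Kli}. By \cite{HK}, the weak stable foliation is of class $C^{1+\alpha'}$ for every $\alpha'<1$.

Fix $o\in\widetilde M$ and identify $\partial\Gamma$ with the circle $S_o\widetilde M$. The unit vector $v(p,\theta)$ at $p$ pointing to $\theta$ is then $C^{1+\alpha'}$, and $\Gamma$ acts on $\partial\Gamma$ by orientation-preserving $C^{1+\alpha'}$ diffeomorphisms. Let $\mathfrak b(p,\theta)$ be the Busemann function, with gradient $-v(p,\theta)$ and $\mathfrak b(o,\theta)=0$. Put
\[B_\gamma(\theta)=\mathfrak b(\gamma^{-1}o,\theta),\qquad P(p,\theta)=|\partial_\theta v(p,\theta)|>0.\]
Then $B_\gamma\in C^{1+\alpha'}$ and $B_{\gamma_1\gamma_2}=B_{\gamma_1}\circ\gamma_2+B_{\gamma_2}$. Also $P(o,\cdot)=1$ and $P(\gamma^{-1}p,\theta)=P(p,\gamma\theta)\gamma'(\theta)$. By cocompactness, $P(p,\theta)\asymp P(q,\theta)$ when $d(p,q)$ is bounded.

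Let $p_t$ be the base point of $\varphi_tv(p,\theta)$. We have
\begin{equation}\label{eq:P}
P(p_t,\theta)\asymp P(p,\theta)\,\|d\varphi_t|_{E_u(v(p,\theta))}\|,\qquad t\in\mathbb R.
\end{equation}
Indeed $\mathfrak e\circ\varphi_t=\mathfrak e$, and by transversality $d\mathfrak e$ has size $\asymp1/P$ on unit unstable vectors.

\begin{lem}\label{lem:proper}
For each $A>0$, only finitely many $\gamma\in\Gamma$ satisfy $|\log\gamma'(\theta)|+|B_\gamma'(\theta)|\le A$ for some $\theta$.
\end{lem}

\begin{proof}
Let $p=\gamma^{-1}o$ and $Y=\partial_\theta\mathfrak b(\cdot,\theta)$, so that $|\log P(p,\theta)|+|Y(p)|\le A$ and $Y(o)=0$. We have $dY=-\langle\partial_\theta v,\cdot\rangle$, and $\partial_\theta v$ is orthogonal to $v$. Hence $Y$ is constant on geodesics ending at $\theta$. Along horocycles centered at $\theta$ it is monotone, with speed $P$.

Let $q$ be the point where the geodesic from $p$ to $\theta$ meets the horocycle through $o$. Suppose the horocyclic arc from $o$ to $q$ has length $L>1$. Flow it for a time $t>0$ until it has length $1$; then $L\lesssim e^{Ct}$. By \eqref{eq:P},
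\[A\ge|Y(q)-Y(o)|\asymp P(o_t,\theta)\gtrsim e^{ct}.\]
So $d(o,q)$ is bounded in terms of $A$. Then $P(p,\theta)\asymp_A P(q,\theta)$, and \eqref{eq:P} bounds $d(p,q)$. Thus $d(o,\gamma^{-1}o)$ is bounded.
\end{proof}

\subsection{Coding}
We use the Bowen--Series coding \cite{BS,Ser,AF}; see also \cite{Pol}. It depends only on $\Gamma$. It consists of finitely many closed arcs $I_a$ with disjoint interiors covering $\partial\Gamma$, and of elements $\gamma_a\in\Gamma$, with the following properties.
\begin{itemize}
\item Each $\gamma_a^{-1}I_a$ is a union of arcs $I_{a'}$. These inclusions define an irreducible one-sided subshift of finite type $\Sigma$.
\item The map equal to $\gamma_a^{-1}$ on $I_a$ is eventually expanding for some Fuchsian realization of $\Gamma$.
\item Write $\gamma_w=\gamma_{w_1}\cdots\gamma_{w_k}$ for a word $w$. After finitely many elements are removed on each side, $\overline w=www\cdots\mapsto[\gamma_w]$ is a bijection from prime periodic orbits of $\Sigma$ to primitive conjugacy classes of $\Gamma$.
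\end{itemize}
All words below are admissible. A word $w$ is \emph{cyclic} if $\overline w\in\Sigma$. We write $[w]$ for its cylinder, $w^-$ for $w$ without its last letter, and $I_w=\gamma_{w^-}I_{w_k}$. The longest common prefix of $x$ and $y$ is $x\wedge y$.

The coding map $\theta:\Sigma\to\partial\Gamma$ is at most two-to-one and satisfies $\theta(wx)=\gamma_w\theta(x)$. Consequently
\begin{equation}\label{eq:inj}
w\mapsto\gamma_w\text{ is boundedly many-to-one on words of a given length.}
\end{equation}
Define $\tau(ax)=B_{\gamma_a}(\theta(x))$ and $\psi(ax)=-\log\gamma_a'(\theta(x))$, with Birkhoff sums $\tau_k$ and $\psi_k$. Put
\[E_k=e^{-z\tau_k-\psi_k},\qquad E=E_1,\qquad B_w=B_{\gamma_w}.\]

\begin{lem}\label{lem:dist}
Let $|w|=k$, $x\in[w]$, $s_*\le\Re z\le1$, $0<\beta<\gamma_0$ and $0<\alpha'<1$.
\begin{enumerate}
\item $\tau_k(x)\ge ck-C$ and $e^{-Ck}\lesssim|I_w|\asymp e^{-\psi_k(x)}\lesssim e^{-\beta\tau_k(x)}$. Also $|I_{uw}|\asymp|I_u||I_w|$.
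\item If $wa$ is admissible, then $\|\gamma_w'\|_{C^{\alpha'}(I_a)}\lesssim|I_w|$ and $\|B_w'\|_{C^{\alpha'}(I_a)}\lesssim1$.
\item If $w$ is cyclic, then $E_k(\overline w)=W_z(\gamma_w)$.
\item $|E_k(x)||I_w|^\alpha\lesssim e^{-c_1k}|I_w|$ for some $c_1>0$.
\item If $\Re z=\delta_0+\eta\ge\delta_0$, then $\sum_{|u|=k}|E_k(uy)|^2\lesssim e^{-c\eta k}$ for all $y\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Expansion gives $d(o,\gamma_uo)\ge c|u|-C$ for every word $u$. So the prefixes of $x$ trace a uniform quasi-geodesic from $o$ to $\theta(x)$. By the Morse lemma, $\gamma_wo$ is at bounded distance from the ray $[o,\theta(x))$. Therefore
\[\tau_k(x)=-\mathfrak b(\gamma_wo,\theta(x))=d(o,\gamma_wo)+O(1).\]
Moreover $e^{\psi_k(x)}=P(\gamma_wo,\theta(x))$. By \eqref{eq:P}, this is comparable to the unstable expansion along the ray up to time $\tau_k(x)$. In particular $e^{-\psi_k}\lesssim e^{-\beta\tau_k}$. Applying both estimates to the powers of a cyclic word gives (3).

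The branches $\gamma_w$ thus contract exponentially. The chain rule and the cocycle identity bound the $C^{\alpha'}$ seminorm of $\log\gamma_w'$ and the $C^{\alpha'}$ norm of $B_w'$ by geometric series. This gives (2) and the rest of (1). Item (4) follows from (1) with $\alpha\beta+s_*>0$.

By (3) and the periodic orbit formula for the pressure, $-2\delta_0\tau-2\psi$ has pressure zero on $\Sigma$. The Ruelle--Perron--Frobenius theorem gives (5) for $\eta=0$. The general case follows from $\tau_k\ge ck-C$.
\end{proof}

\subsection{The dynamical determinant}
Since $\sum_{|w|=k}|I_w|=2\pi$, the series
\begin{equation}\label{eq:d}
d_\rho(z)=\exp\Big(-\sum_{k\ge1}\frac1k\sum_{w\text{ cyclic},\,|w|=k}W_z(\gamma_w)\tr\rho(\gamma_w)^{-1}\Big)
\end{equation}
converges for $\Re z>0$.

\begin{lem}\label{lem:det}
The function $d_\rho$ extends holomorphically to $\{\Re z>-\gamma_0\}$, and its zeros there are the points of $\Res(\rho)$.
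\end{lem}

\begin{proof}
By \cite{DZ} and \cite[Theorem 4]{DG}, the function
\[\exp\Big(-\sum_{[\gamma]\text{ primitive}}\sum_{k\ge1}\frac{e^{-zk\ell(\gamma)}\tr\rho(\gamma)^{-k}}{k\,|\det(1-P_\gamma^k)|}\Big)\]
is entire with zero set $\Res(\rho)$. Here $P_\gamma$ is the linearized Poincar\'e map, so $|\det(1-P_\gamma^k)|^{-1}=\Lambda^{-k}+O(\Lambda^{-2k})$. The error terms are summable for $\Re z>2\delta_0$, hence for $\Re z>-\gamma_0$. Each exceptional orbit of the coding contributes a factor $\det(1-W_z(\gamma)\rho(\gamma)^{-1})^{\pm1}$. This is holomorphic and nonzero for $\Re z>-\gamma_0$, because $\Lambda(\gamma)\ge e^{\gamma_0\ell(\gamma)}$.
\end{proof}

\section{Reduction to a matrix over the group algebra}\label{sec:red}

Let $\rho$ act on $V$. For $f:\Sigma\to V$ define
\[Lf(x)=\sum_aE(ax)\rho(\gamma_a)^{-1}f(ax),\qquad Hf(x)=\sup_{y\ne x,\ y_1=x_1}\frac{|f(x)-f(y)|}{|I_{x\wedge y}|^\alpha},\]
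and $\|f\|_\alpha=\|f\|_\infty+\|Hf\|_\infty$. Thus $L^kf(x)=\sum_{|u|=k}E_k(ux)\rho(\gamma_u)^{-1}f(ux)$.

Choose an admissible successor for each letter. Let $x_w\in[w]$ be the sequence obtained by continuing $w$ with these successors. Let $\Pi_jf$ be the function equal to $f(x_w)$ on each cylinder $[w]$ of length $j$.

For a small $c_0>0$, let $\mathfrak A_D$ be the Banach $*$-algebra of series $a=\sum a_\gamma\otimes\gamma$, $a_\gamma\in M_D(\CC)$, with norm $\sum e^{c_0|\gamma|}\|a_\gamma\|$. For $R\ge2$ put
\[Q_R=\{s_*<\Re z<1,\ |\Im z|<R+1\}.\]
Let $m=\lceil C\log R\rceil$ with $C$ large, let $\Pi=\Pi_m$, and let $D\le R^{C'}$ be the number of words of length $m$. Each $\Pi L^k\Pi$ is the image under $\rho$ of a $D\times D$ matrix over $\CC[\Gamma]$, which we denote by $\mathcal L_k(z)$.

\begin{prop}\label{prop:red}
There are holomorphic maps $\mathcal D:Q_R\to\mathfrak A_D$ and $\mathcal G:Q_R\to\mathfrak A_1$, of norm at most $R^C$ and independent of $\rho$, with the following properties.
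\begin{enumerate}
\item $d_\rho(z)=e^{\tr\rho(\mathcal G(z))}\det(1-\rho(\mathcal D(z)))$.
\item For $\Re z>0$, $(1-\mathcal D(z))^{-1}=\sum_{k\ge0}\mathcal L_k(z)$ in $M_D(\ell^1(\Gamma))$.
\item If $z\in Q_R\cap\Res(\rho)$, there is $f\neq0$ with $Lf=f$ and $\|f\|_\alpha\le R^C\|f\|_\infty$.
\end{enumerate}
\end{prop}

The proof uses a telescoping expansion over cylinders, as in Ruelle \cite{Rue}.

\begin{proof}
\textbf{1.} Put $\hat f(w)=f(x_w)$ if $|w|=m$, and $\hat f(w)=f(x_w)-f(x_{w^-})$ if $|w|>m$. Then $f=\sum\hat f(w)\one_{[w]}$. On $\ker\Pi$ we have $\|f\|_\alpha\asymp\sup_w|\hat f(w)||I_w|^{-\alpha}$, uniformly in $m$.

Discard the words with $|w|>m$ and $x_w=x_{w^-}$, for which $\hat f(w)$ always vanishes. The remaining $\one_{[w]}$ with $|w|\le j$ form a basis of the scalar functions in the range of $\Pi_j$. The dual basis is $f\mapsto\hat f(w)$.

Define $\tr^\flat T=\lim_j\tr\Pi_jT\Pi_j$ when the limit exists. Computing in the basis of cylinders of length $j$, we see that $\tr^\flat L^k$ is the inner sum in \eqref{eq:d}. If $T$ has finite rank and is bounded on $C^0$, then $\tr^\flat T=\tr T$, because $\Pi_j\to1$ strongly on $C^0$.

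\textbf{2.} Let $S=(1-\Pi)L(1-\Pi)$ and expand $S^k=\sum_{|u|=k}S_u\otimes\rho(\gamma_u)^{-1}$. We claim that
\begin{equation}\label{eq:Su}
\|S_u\|_{\alpha}+|\tr^\flat S_u|\lesssim e^{-c_1k/2}|I_u|.
\end{equation}
For $|w|>m$ we have
\[\widehat{Lf}(w)=\sum_a\rho(\gamma_a)^{-1}\Big(E(x_{aw})\hat f(aw)+\hat E(aw)\sum_v\hat f(v)\Big),\]
where $v$ runs over the proper prefixes of $aw$ of length at least $m$. So $\widehat{S_uf}(w)$ is a sum over chains $w=w^0,w^1,\dots,w^k$ of words of length greater than $m$, in which $w^i$ is a prefix of $u_{k+1-i}w^{i-1}$. Call step $i$ \emph{full} if $w^i=u_{k+1-i}w^{i-1}$.

Let $y^0=x_w$ and $y^i=u_{k+1-i}y^{i-1}$, so that $y^i\in[w^i]$. Set
\[\varpi_i=e^{-\alpha\psi_{|w^i|}(y^i)}\asymp|I_{w^i}|^\alpha,\qquad \kappa_i=|E(y^i)|e^{-\alpha\psi(y^i)}\asymp1.\]
Multiply the coefficient of step $i$ by $\varpi_i/\varpi_{i-1}$. Fix $\eps>0$ and $\alpha'\in(\alpha,1)$, and take $m/\log R$ large. The full step then has modulus at most $(1+\eps)\kappa_i$. The other steps from $w^{i-1}$ have total modulus at most
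\[CR\,|I_{w^{i-1}}|^{\alpha'-\alpha}\le\eps\, e^{-c(|w^{i-1}|-m)}\kappa_i.\]
By Lemma \ref{lem:dist}(4), $\prod\kappa_i\lesssim e^{-c_1k}|I_u|$. Choosing $1+2\eps\le e^{c_1/2}$ gives the norm bound.

A chain with $w^k=w$ exists only if $w$ is a prefix of $uuu\cdots$, which leaves at most one $w$ of each length. Such a chain has a step that is not full, and the first one starts from a word of length at least $|w|$. So the diagonal entry at $w$ gains a factor $e^{-c(|w|-m)}$. Summing over $|w|$ proves \eqref{eq:Su}.

\textbf{3.} For $|t|\le1$ define
\[\mathcal G_t=-\sum_{k\ge1}\frac{t^k}k\sum_{|u|=k}(\tr^\flat S_u)\gamma_u^{-1},\qquad \mathcal D_t=t\,\Pi L\Pi+\sum_{k\ge0}t^{k+2}\,\Pi LS^k(1-\Pi)L\Pi,\]
where in $\mathcal D_t$ each $\rho(\gamma)$ is replaced by $\gamma$. The $k$-th terms are supported on $|\gamma|\le C(k+2)$. By \eqref{eq:Su} they have $\ell^1$ norm at most $R^Ce^{-c_1k/2}$. So the series converge in $\mathfrak A_1$ and $\mathfrak A_D$ if $c_0$ is small. Put $\mathcal G=\mathcal G_1$ and $\mathcal D=\mathcal D_1$.

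The operator $L-S$ has finite rank, and $1-\rho(\mathcal D_t)$ is the Schur complement of $1-tL$. For small $t$, Step 1 therefore gives
\[\exp\Big(-\sum_k\frac{t^k}k\tr^\flat(L^k-S^k)\Big)=\det\big((1-tL)(1-tS)^{-1}\big)=\det(1-\rho(\mathcal D_t)).\]
The Schur complement formula also gives $(1-\mathcal D_t)^{-1}=\sum t^k\mathcal L_k$ as formal series. When $\Re z>0$, all these series converge at $t=1$. This proves (2), and (1) follows by analytic continuation in $z$.

If $z\in\Res(\rho)$, then by (1) and Lemma \ref{lem:det} there is $f_0\ne0$ in the range of $\Pi$ with $\rho(\mathcal D)f_0=f_0$. The function $f=f_0+(1-S)^{-1}(1-\Pi)Lf_0$ satisfies (3).
\end{proof}

\section{Probabilistic estimates at polynomial frequencies}\label{sec:prob}

\subsection{Traces of random representations}
We use two results on $\rho_n$.

\begin{thm}[Magee--Puder--van Handel \cite{MPvH}]\label{thm:strong}
For every $a\in M_D(\CC[\Gamma])$, $\|\rho_n(a)\|\to\|\lambda(a)\|$ in probability.
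\end{thm}

Let $\mathcal P_0$ be the set of primitive conjugacy classes modulo inversion. For $\gamma\in\mathcal P_0$ and $d\ge1$, let $Z_{\gamma,d}$ be independent Poisson variables of mean $1/d$. Define class functions on $\Gamma\setminus\{e\}$ by
\[t_n=\tr\rho_n,\qquad t_\infty(\gamma^{\pm k})=\sum_{d\mid k}dZ_{\gamma,d}-1.\]

\begin{thm}[Puder--Zimhoni \cite{PZ}, Maoz \cite{Mao}]\label{thm:poisson}
Any finite family of the variables $t_n(\gamma)$, $\gamma\neq e$, converges to the corresponding family $t_\infty(\gamma)$, in law and with all joint moments.
\end{thm}

Let $\|\cdot\|_*$ be the norm of the full group $C^*$-algebra $C^*(\Gamma)$. For $a\in\CC[\Gamma]$ and $2\le n\le\infty$ put $\Theta_n(a)=\sum_{\gamma\ne e}a_\gamma t_n(\gamma)$. For finite $n$ this equals $\tr\rho_n(a)-(n-1)a_e$, which makes sense for all $a\in C^*(\Gamma)$. The next estimate is proved in Appendix \ref{app}.

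\begin{prop}\label{prop:mom}
There is $C_0$ with the following property. Let $q\ge2$ and $p\le4$. Let $a_1,\dots,a_p\in\CC[\Gamma]$ be supported on $|\gamma|\le q$, with $\|a_i\|_*\le1$. Then $\Phi_n=\prod_i\Theta_n(a_i)$ satisfies
\[|\EE\Phi_n|\le q^{C_0},\qquad|\EE\Phi_n-\EE\Phi_\infty|\le q^{C_0}/n.\]
\end{prop}

Let $\mathcal S\subset C^*(\Gamma)$ consist of the sums $a=\sum_la_l$, with $a_l$ supported on $|\gamma|\le q_l$, $q_l\ge2$, and $\sum q_l^{C_0}\|a_l\|_*<\infty$. Let $\|a\|_{\mathcal S}$ be the infimum of the last sum. Since $\overline{\Theta_n(a)}=\Theta_n(a^*)$, Proposition \ref{prop:mom} shows that $\sum_l\Theta_n(a_l)$ converges in $L^4$, uniformly in $n\le\infty$. Hence for $a_i\in\mathcal S$ the variables $\Theta_n(a_i)$ converge jointly in law, to limits that we denote by $\Theta_\infty(a_i)$. For $p\le4$,
\begin{equation}\label{eq:mom}
\|\Theta_n(a)\|_{L^4}\le\|a\|_{\mathcal S},\qquad
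\Big|\EE\prod_{i\le p}\Theta_n(a_i)-\EE\prod_{i\le p}\Theta_\infty(a_i)\Big|\le\frac1n\prod_{i\le p}\|a_i\|_{\mathcal S}.
\end{equation}

\begin{lem}\label{lem:calc}
There is $k_0$ with the following property. Let $y\in\mathfrak A_D$ be self-adjoint of norm at most $1$, and let $h\in C^\infty([-1,1])$. Then the sum $\tr_Dh(y)$ of the diagonal entries of $h(y)$ satisfies $\|\tr_Dh(y)\|_{\mathcal S}\lesssim D\|h\|_{C^{k_0}}$.
\end{lem}

\begin{proof}
Let $y_l$ be the restriction of $y$ to $|\gamma|\le l$, and let $T_k$ be the $k$-th Chebyshev polynomial. The difference $T_k(y_l)-T_k(y_{l-1})$ is supported on $|\gamma|\le kl$. Its $C^*$-norm is at most $\min(2,C^ke^{-c_0l})$. Summing over $l$ gives $\|\tr_DT_k(y)\|_{\mathcal S}\lesssim D(1+k)^{2C_0+1}$. The Chebyshev coefficients of $h$ are $O(\|h\|_{C^{k_0}}(1+k)^{-k_0})$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:box}}
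Put
\[\mathcal K_R=\{\delta_0+R^{-1}\le\Re z\le\tfrac12,\ |\Im z|\le R\},\qquad y_z=R^{-2C_1}(1-\mathcal D(z))^*(1-\mathcal D(z)),\]
with $C_1$ chosen so that $y_z$ has norm at most $1$ in $\mathfrak A_D$. By Proposition \ref{prop:red}(1), the theorem follows from the next statement.

\begin{prop}\label{prop:good}
There is $C_2$ such that $\lambda(y_z)\ge4R^{-C_2}$ on $\mathcal K_R$. The event $\Omega_n(R)$ that $\rho_n(y_z)\ge R^{-C_2}$ for all $z\in\mathcal K_R$ has probability at least $1-R^C/n$.
\end{prop}

\begin{proof}
\textbf{1.} Surface groups have the rapid decay property \cite{Jol}: if $a\in\CC[\Gamma]$ is supported on $|\gamma|\le q$, then $\|\lambda(a)\|\lesssim(1+q)^C\|a\|_{\ell^2}$. Apply it to each entry of $\mathcal L_k(z)$. By \eqref{eq:inj} and Lemma \ref{lem:dist}(5),
\[\|\lambda(\mathcal L_k(z))\|\lesssim D(1+k)^Ce^{-c(\Re z-\delta_0)k}.\]
So $\sum_k\lambda(\mathcal L_k(z))$ is holomorphic on $Q_R\cap\{\Re z>\delta_0\}$, with norm at most $R^C$ on $\mathcal K_R$. By Proposition \ref{prop:red}(2) and analytic continuation, it inverts $1-\lambda(\mathcal D(z))$. This proves the first claim.

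\textbf{2.} Let $\eps=R^{-C_2}$ and fix $z\in\mathcal K_R$. Take $h\ge0$ equal to $1$ on $[-1,2\eps]$ and to $0$ on $[3\eps,1]$, with $\|h\|_{C^{k_0}}\le R^C$. Put $a=\tr_Dh(y_z)$. Then $\lambda(a)=0$, so $a_e=0$ and $\Theta_n(a)=\tr h(\rho_n(y_z))\ge0$.

Theorem \ref{thm:strong} extends to $\mathfrak A_D$ by truncation. Applied to $1-y_z$, it shows that $\Theta_n(a)=0$ a.a.s. Hence $\Theta_\infty(a)=0$, and \eqref{eq:mom} with Lemma \ref{lem:calc} gives $\EE\Theta_n(a)\le R^C/n$ for every $n$. So $\rho_n(y_z)\ge2\eps$ with probability at least $1-R^C/n$.

By Cauchy's estimates, $z\mapsto y_z$ is $R^C$-Lipschitz on $\mathcal K_R$. A union bound over a net of $R^{C}$ points concludes the proof.
\end{proof}

\section{High frequency spectral gap}\label{sec:high}

We prove Theorem \ref{thm:high}. Let $z=s+i\xi\in\Res(\rho)$, with $-\gamma_0/2+\eps\le s\le0$ and $h=1/|\xi|$ small. Choose $\alpha<1$ and $\beta<\gamma_0$, depending only on $\eps$, such that
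\begin{equation}\label{eq:exp}
\alpha+2s/\beta\ge\eps/\gamma_0.
\end{equation}
Let $f=Lf$ be given by Proposition \ref{prop:red}(3). We integrate on $\Sigma$ against Lebesgue measure, which gives $[w]$ the mass $|I_w|$.

\subsection{Regularity of eigenfunctions}
\begin{lem}\label{lem:LY}
We have $\|Hf\|_{L^2}\lesssim h^{-\alpha}\|f\|_{L^2}$.
\end{lem}

\begin{proof}
If $x_1=y_1$, Lemma \ref{lem:dist}(2) and $\min(1,t)\le t^\alpha$ give
\[|E_k(ux)-E_k(uy)|\lesssim h^{-\alpha}|I_{x\wedge y}|^\alpha|E_k(ux)|.\]
Let $L_0$ be the scalar transfer operator with weight $e^{-\psi}$. From $f=L^kf$ and Lemma \ref{lem:dist}(4) we get, pointwise,
\[Hf\le Ce^{-c_1k}L_0^k(Hf)+C_kh^{-\alpha}L_0^k|f|.\]
The operators $L_0^k$ are uniformly bounded on $L^1$ and $L^\infty$, hence on $L^2$. For a large fixed $k$, the first term is absorbed by the left-hand side.
\end{proof}

\begin{lem}\label{lem:osc}
Let $\Phi$ be a real function on $I_a$ with $|\Phi'|\gtrsim1$ and $\|\Phi'\|_{C^\alpha}\lesssim1$. For $\nu\ge1$ and $A:[a]\to\CC$,
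\[\Big|\int_{[a]}e^{i\nu\Phi}A\Big|\lesssim\nu^{-\alpha}\int_{[a]}(|A|+HA).\]
\end{lem}

\begin{proof}
Let $G=A/\Phi'$, so that $|G|+HG\lesssim|A|+HA$. Partition $[a]$ into maximal cylinders with $|I_w|\le1/\nu$, and let $\tilde G=G(x_w)$ on each of them. Then $\int|G-\tilde G|\le\nu^{-\alpha}\int HG$ and $\sup|\tilde G|\lesssim\int(|G|+HG)$.

View $\tilde G$ as a step function on $I_a$. If two adjacent steps have longest common prefix $v$, then $|I_v|>1/\nu$. The jump between them is at most $2|I_v|^{\alpha-1}\int_{[v]}HG$. Each $v$ arises boundedly often. Summing a geometric series at each point, we find that $\tilde G$ has total variation $O(\nu^{1-\alpha}\int HG)$. One integration by parts in $\int\Phi'e^{i\nu\Phi}\tilde G$ finishes the proof.
\end{proof}

\subsection{Separation of the phases}
Fix a letter $a$ and a point $\theta_0\in I_a$. Let $\mathcal U$ be the set of words $u$ such that $ua$ is admissible, $|I_u|\le h$, and $|I_v|>h$ for every proper nonempty suffix $v$ of $u$. Every left-infinite past of $a$ ends with exactly one $u\in\mathcal U$.

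We have $|I_u|\asymp h$ on $\mathcal U$. So each point of $\Sigma$ lies in boundedly many of the cylinders $[u]$. Since $\gamma_u\theta_0\in I_u$, the map $u\mapsto\gamma_u$ is boundedly many-to-one on $\mathcal U$. Put $d(u,u')=|B_u'(\theta_0)-B_{u'}'(\theta_0)|\lesssim1$.

\begin{lem}\label{lem:sep}
Any interval of length $h$ contains $B_u'(\theta_0)$ for $O(1)$ words $u\in\mathcal U$. Moreover, for $u,u'\in\mathcal U$,
\[\|B_u'-B_{u'}'\|_{C^\alpha(I_a)}\lesssim h+\min_{I_a}|B_u'-B_{u'}'|.\]
\end{lem}

\begin{proof}
Let $t$ be the right-hand side, with the minimum attained at $\theta_1$. Choose suffixes $v,v'$ of $u,u'$ with $|I_v|\asymp|I_{v'}|\asymp t$. If $u=wv$, then $B_u-B_v=B_w\circ\gamma_v$. So $\|B_u'-B_v'\|_{C^\alpha}\lesssim t$ by Lemma \ref{lem:dist}(2), and likewise for $u',v'$.

Put $\gamma=\gamma_{v'}\gamma_v^{-1}$, so that $B_{v'}-B_v=B_\gamma\circ\gamma_v$. At the point $\gamma_v\theta_1$ we have $\gamma'\asymp1$ and $|B_\gamma'|\lesssim1$. By Lemma \ref{lem:proper}, $\gamma$ lies in a fixed finite set. Hence $\|B_{v'}'-B_v'\|_{C^\alpha}\lesssim t$, which gives the second claim.

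If $d(u,u')\le h$, we may take $v=u$ and $v'=u'$. Then $\gamma_{u'}\gamma_u^{-1}$ lies in a fixed finite set, which gives the first claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:high}}
Iterating $f=Lf$ along $\mathcal U$, we get on $[a]$
\[f=\sum_{u\in\mathcal U}e^{-i\xi B_u}f_u,\qquad f_u(x)=\big(e^{-sB_u}\gamma_u'\big)(\theta(x))\,\rho(\gamma_u)^{-1}f(ux).\]
By Lemma \ref{lem:dist},
\[(|f_u|+Hf_u)(x)\lesssim h^{1+s/\beta}(|f|+h^\alpha Hf)(ux).\]
Let $N_u$ be the norm of the left-hand side in $L^2([a])$. A change of variables, the bounded overlap of the $[u]$ and Lemma \ref{lem:LY} give
\[\sum_uN_u^2\lesssim h^{1+2s/\beta}\|f\|_{L^2}^2.\]
Next,
\[\Big|\int_{[a]}e^{-i\xi(B_u-B_{u'})}\langle f_u,f_{u'}\rangle\Big|\lesssim\Big(1+\frac{d(u,u')}h\Big)^{-\alpha}N_uN_{u'}.\]
If $d(u,u')\le Ch$ this is Cauchy--Schwarz. Otherwise, by Lemma \ref{lem:sep}, we may apply Lemma \ref{lem:osc} with $\Phi=\pm(B_u-B_{u'})/d(u,u')$ and $\nu=d(u,u')/h$.

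Lemma \ref{lem:sep} also gives $\sum_{u'}(1+d(u,u')/h)^{-\alpha}\lesssim h^{\alpha-1}$. Applying Schur's test and summing over $a$, we obtain
\[\|f\|_{L^2}^2\lesssim h^{\alpha+2s/\beta}\|f\|_{L^2}^2.\]
By \eqref{eq:exp}, this bounds $h$ from below, independently of $\rho$. \qed

\section{Proof of the main theorem}\label{sec:main}

Let $g_\omega=e^{2F_\omega}g_0$. The Anosov condition is open. So if $g_\omega$ is Anosov, there is $J$ such that it remains Anosov for all values of the variables of level $j>J$. By Fubini's theorem we may freeze the first $J$ levels and absorb them in $g_0$. We therefore assume that the sum \eqref{eq:F} runs over $j>J$ and that every $g_\omega$ is Anosov.

These metrics form a compact family in $C^\infty$. In \S\S\ref{ss:dep}--\ref{ss:sqrt}, constants are uniform over this family and probabilities refer to $\omega$.

\subsection{Dependence on the metric}\label{ss:dep}
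The next lemma is a form of smooth structural stability; compare \cite{LMM}.

\begin{lem}\label{lem:smooth}
Let $g$ be in the family, $k\ge1$, $\|F\|_{C^{k+3}}\le1$ and $g_s=e^{2sF}g$. At $s=0$, the closed geodesic of $\gamma\ne e$ moves with speed $O(1)$, and
\[\partial_s\ell(\gamma)=\int_\gamma F,\qquad|\partial_s^k\ell(\gamma)|+|\partial_s^k\log\Lambda(\gamma)|\le C_k|\gamma|.\]
\end{lem}

\begin{proof}
The identity is the first variation formula. Identify the unit tangent bundles by scaling. Cut the closed orbit by $N=O(|\gamma|)$ transversals, at time intervals $\asymp1$. Consider the Poincar\'e maps together with their action on tangent lines near $E_u$. They define maps $f_{i,s}$ near $0\in\mathbb R^3$, with uniformly bounded $C^k$ norms in $(s,x)$.

The closed orbit of $g_s$, with its unstable line, solves $x_{i+1}=f_{i,s}(x_i)$ for $i\in\mathbb Z/N$. The linearized maps are block triangular. One block is the hyperbolic Poincar\'e cocycle, and the other contracts slopes. So the linearized equation has a uniformly bounded inverse on $\ell^\infty(\mathbb Z/N,\mathbb R^3)$. By the implicit function theorem, the first $k$ derivatives of the $x_i(s)$ are uniformly bounded. Finally, $\ell$ and $\log\Lambda$ are sums of $N$ functions of $(s,x_i)$ with bounded $C^k$ norms.
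\end{proof}

\subsection{Square-root cancellation}\label{ss:sqrt}
Fix $K\ge1$ and let $\xi$ be large. Set
\[T=\log\xi,\qquad j=\lfloor T^{1/3}\rfloor,\qquad r=2^{-j},\qquad\mathcal R=\{-K\le\Re z\le0,\ \xi\le|\Im z|\le2\xi\}.\]
Let $\mathcal C$ be the set of cyclic words of length at most $KT$. It has $\xi^{O(K)}$ elements.

\begin{lem}\label{lem:count}
Fix $p\geq1$ and a metric of the family. Let $G\subset M$ be the union of the closed geodesics of $p$ words of $\mathcal C$. At most $\xi^{o(1)}$ words of $\mathcal C$ have their closed geodesic inside the $10r$-neighborhood of $G$. The bound is uniform in $G$ and in the metric.
\end{lem}

\begin{proof}
Cut $G$ into $O(T)$ segments, each much shorter than the injectivity radius. Let $u$ be a word as in the statement, and consider any arc of its geodesic of small fixed length. By the pigeonhole principle, two points of this arc at distance $\gtrsim1/T$ lie within $10r$ of the same segment. So, up to orientation, the arc and the segment are $O(rT)$-close in $SM$ at these points.

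Since $rT\le r^{1/2}$, suitable lifts of the two geodesics stay within distance $1$ of each other for a time $cj$. Thus every arc of length at most $cj$ of the axis of $\gamma_u$ stays within distance $1$ of a lift of one of the $p$ geodesics.

Cut $u$ into $O(T/j)$ blocks of length at most $c'j$, with $c'$ small. By the Morse lemma, the prefixes of $u$ trace a path at bounded distance from the axis of $\gamma_u$. So for each block $v$, the points $o$ and $\gamma_vo$ are at bounded distance from the ends of a lift of an arc of one of the $p$ geodesics, of length at most $cj$.

Up to bounded error there are $O(Tj)$ such arcs. This leaves $O(Tj)$ choices for $\gamma_v$, and hence for $v$ by \eqref{eq:inj}. The number of words $u$ is therefore at most
\[KT\,(CTj)^{O(T/j)}=e^{o(T)}.\qedhere\]
\end{proof}

\begin{prop}\label{prop:sqrt}
Let $z\in\mathcal R$ and $\mathcal C'\subset\mathcal C$, and let $|c_u|\le1$, all independent of $\omega$. For every $A$,
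\[\PP\Big(\Big|\sum_{u\in\mathcal C'}c_uW_z(\gamma_u)\Big|>\xi\Big(\sum_{u\in\mathcal C'}|W_z(\gamma_u)|^2\Big)^{1/2}\Big)\le C_{K,A}\,\xi^{-A},\]
where $W_z$ is computed for $g_\omega$.
\end{prop}

\begin{proof}
\textbf{1.} Condition on all the variables except those of level $j$. Let $\bar g$ be the metric in which the latter are set to $0$, and let $\overline W_u$ be the value of $|W_z(\gamma_u)|$ for $\bar g$. The level $j$ part of $F_\omega$ has $C^4$ norm $O(2^{4j-j^2})$. By Lemma \ref{lem:smooth}, for all values of the level $j$ variables, closed geodesics move by less than $r/10$, and $|W_z(\gamma_u)|\asymp\overline W_u$ on $\mathcal C$.

Expand the $2p$-th moment of the sum over pairs of tuples $\mathbf u,\mathbf u'\in(\mathcal C')^p$. Let $G(\mathbf u)$ be the union of the $\bar g$-geodesics of $\mathbf u$, and put $\overline W_{\mathbf u}=\prod_l\overline W_{u_l}$. Call a pair \emph{close} if $G(\mathbf u)$ and $G(\mathbf u')$ are at Hausdorff distance at most $10r$. By Lemma \ref{lem:count} and Schur's test, close pairs contribute at most $\xi^{o(1)}(\sum\overline W_u^2)^p$.

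\textbf{2.} Consider a pair that is not close. By symmetry, assume that a point of $G(\mathbf u')$ is at distance more than $10r$ from $G(\mathbf u)$. Choose $p_{j,i}$ within $r$ of that point. For all values of the level $j$ variables, the geodesics of $\mathbf u$ avoid the support of $\chi_{j,i}$. One geodesic of $\mathbf u'$ spends a length $\gtrsim r$ in $\{\chi_{j,i}=1\}$. Since $\chi_{j,i}\ge0$, the phase $\Phi=\sum_l\ell(\gamma_{u'_l})-\sum_l\ell(\gamma_{u_l})$ satisfies
\[\frac{\partial\Phi}{\partial\omega_{j,i}}\gtrsim2^{-j^2-j}=\xi^{-o(1)}.\]
By Lemma \ref{lem:smooth}, the derivatives in $\omega_{j,i}$ of each positive order of $\Phi$, and of the logarithm of the product of the $|W_z|$, are $O(T)$. The density of $\omega_{j,i}$ is smooth and compactly supported. Repeated integration by parts against $e^{i(\Im z)\Phi}$ shows that the pair contributes $O(\xi^{-N})\overline W_{\mathbf u}\overline W_{\mathbf u'}$, for every $N$.

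There are $\xi^{O(Kp)}$ pairs. So the $2p$-th moment is at most $\xi^{o(1)}(\sum\overline W_u^2)^p$. Markov's inequality with $2p>A$ concludes the proof.
\end{proof}

Let $v,w$ be words and $N\ge|w|$. Let $\mathcal W(w,v,N)$ be the set of words $u$ of length $N$ that begin with $w$ and for which $uv$ is cyclic. We say that $(g,\rho)$ has property $\mathbf P(K,\xi)$ if
\[\Big\|\sum_{u\in\mathcal W(w,v,N)}W_z(\gamma_{uv})\rho(\gamma_u)^{-1}\Big\|\le\xi^2\dim\rho\,\Big(\sum_{u\in\mathcal W(w,v,N)}|W_z(\gamma_{uv})|^2\Big)^{1/2}\]
whenever $z\in\mathcal R$ and $N+|v|\le K\log\xi$.

There are $\xi^{O(K)}$ triples $(w,v,N)$. The $z$-derivative of the sum on the left is at most $\xi^{O(K)}$ times the square root on the right. So it suffices to apply Proposition \ref{prop:sqrt} to each matrix entry, on a net of $\xi^{O(K)}$ values of $z$. For every fixed $\rho$ and every $A$ we get
\begin{equation}\label{eq:fail}
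\PP\big(\mathbf P(K,\xi)\text{ fails for }(g_\omega,\rho)\big)\le C_{K,A}(\dim\rho)^2\xi^{-A}.
\end{equation}

\subsection{From closed geodesics to resonances}
\begin{prop}\label{prop:crit}
Fix an Anosov metric $g$, $\eps>0$ and $N_0\ge1$. There is an integer $K$ such that the following holds for large $\xi$. If $\dim\rho\le\xi^{N_0}$ and $(g,\rho)$ has property $\mathbf P(K,\xi)$, then $\Res(\rho)$ does not meet $\{\Re z\ge\delta_0+\eps,\ \xi\le|\Im z|\le2\xi\}$.
\end{prop}

\begin{proof}
Suppose $z$ is such a resonance. By Proposition \ref{prop:red}(3) there is $f=Lf$ with $\|f\|_\infty=1$ and $\|f\|_\alpha\le\xi^C$. Let $N=\lceil K_0\log\xi\rceil$, with $K_0\ge1$ to be chosen. Fix $x\in\Sigma$ and a letter $a$. We bound $L^N(\one_{[a]}f)(x)$.

\textbf{1.} Let $C_3$ be a large integer depending on $g$. By irreducibility there is a word $v$, of length $C_3N+O(1)$, that begins with the first $C_3N$ letters of $x$ and for which $va$ is admissible. Put
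\[\kappa=E_{|v|}(vx_a),\qquad F(y)=\kappa^{-1}E_{|v|}(vy)\quad(y\in[a]).\]
By Lemma \ref{lem:dist}(2), $|F|\asymp1$ and $\|1/F\|_\alpha\lesssim\xi$.

Let $u$ have length $N$ and begin with $a$. Then $ux$ is admissible exactly when $uv$ is cyclic. In that case
\[W_z(\gamma_{uv})=\kappa\,E_N(\overline{uv})F(\overline{uv})=\kappa\,E_N(ux)F(ux)\big(1+O(\xi e^{-cC_3N})\big).\]
Take $K\ge|\delta_0|$ with $N+|v|\le K\log\xi$. There are at most $e^{CN}$ words $u$, so for $C_3$ large the error term is negligible by Cauchy--Schwarz. Let $w$ begin with $a$ and have length $k\le N$. Property $\mathbf P(K,\xi)$ and Lemma \ref{lem:dist}(5) give
\begin{equation}\label{eq:block}
\Big\|\sum_{u\in\mathcal W(w,v,N)}E_N(ux)F(ux)\rho(\gamma_u)^{-1}\Big\|\lesssim\xi^{N_0+2}|E_k(x_w)|\,e^{-c\eps(N-k)}.
\end{equation}

\textbf{2.} Telescope $f/F$ on $[a]$:
\[f/F=\sum_{|w|\le N}f_w\one_{[w]}+\tilde f.\]
Here $f_w\in V$ satisfies $|f_w|\le\xi^C|I_w|^\alpha$, and $|\tilde f|\le\xi^C|I_u|^\alpha$ on each cylinder $[u]$ of length $N$. By \eqref{eq:block}, Lemma \ref{lem:dist}(4) and $\sum_{|w|=k}|I_w|=2\pi$,
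\[|L^N(\one_{[a]}f)(x)|\lesssim\xi^{C+N_0}\sum_{k\le N}e^{-c_1k}e^{-c\eps(N-k)}+\xi^Ce^{-c_1N}.\]
No constant here depends on $K_0$. For $K_0$ large, the right-hand side tends to $0$ as $\xi\to\infty$, uniformly in $x$. Summing over $a$ contradicts $f=L^Nf$.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:main}}
Let $\xi$ range over powers of $2$. There are countably many finite permutation representations $\rho$ of $\Gamma$. By \eqref{eq:fail} and the Borel--Cantelli lemma, almost surely each of them has property $\mathbf P(K,\xi)$ for every integer $K$ and all $\xi\ge\xi_0(\omega,\rho,K)$. Proposition \ref{prop:crit} gives (2).

For integers $K$ and $N_0$, let $q_n(\omega)$ be the probability over $\phi_n$ that $\mathbf P(K,\xi)$ fails for $(g_\omega,\rho_n)$ at some $\xi\ge n^{1/N_0}$. By \eqref{eq:fail} and Fubini's theorem, $\sum_n\EE q_n<\infty$. So almost surely $q_n(\omega)\to0$ for all $K$ and $N_0$.

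Fix such an $\omega$ and $\eps>0$. Choose $N_0$ larger than the constant of Theorem \ref{thm:box} for $g_\omega$, and then $K$ by Proposition \ref{prop:crit}. In $\{\Re z\ge\delta_0+\eps\}$, Theorem \ref{thm:box} a.a.s.\ excludes new resonances with $|\Im z|\le2n^{1/N_0}$. Proposition \ref{prop:crit} a.a.s.\ excludes the others. Thus $\beta_n\le\delta_0+\eps$ a.a.s. The bound $\beta_n\ge\delta_0-\eps$ follows from Theorem \ref{thm:opt}, which we prove next. \qed

\section{Optimality}\label{sec:opt}

The metric is now any fixed Anosov metric. Put $u_n=\log|d_{\rho_n}|$.

\subsection{The limiting determinant}
Let $\gamma$ run over the elements that code the prime periodic orbits of $\Sigma$. Define
\[u_\infty(z)=-\Re\sum_\gamma\sum_{k\ge1}\frac1kt_\infty(\gamma^k)W_z(\gamma)^k,\qquad\mu(z)=-\frac12\Re\sum_\gamma W_z(\gamma)^2.\]
For $\Re z\ge\delta_0$ we have $|W_z(\gamma)|\le e^{-(\delta_0+\gamma_0)\ell(\gamma)}$. By Lemma \ref{lem:dist}(5), $\sum|W_z(\gamma)|^3$ is bounded there, and $\sum|W_z(\gamma)|^2$ converges for $\Re z>\delta_0$.

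For primitive $\gamma$ we have $\EE t_\infty(\gamma)=0$, $\EE t_\infty(\gamma^2)=1$ and $\|t_\infty(\gamma^k)\|_{L^4}\lesssim k^2$. So the terms with $k\ge3$ and the exceptional orbits of the coding converge absolutely in $L^4$. After centering, the terms with $k=1,2$ form sums of independent harmonic functions with summable variances. Hence $u_\infty$ is almost surely harmonic on $\{\Re z>\delta_0\}$. Uniformly on this half-plane,
\begin{equation}\label{eq:uinf}
u_\infty(z)=\mu(z)-2\sum_{\gamma\in\mathcal P_0}(Z_{\gamma,1}-1)\Re W_z(\gamma)+O_{L^4}(1).
\end{equation}

\begin{lem}\label{lem:az}
For $z$ in the interior $U$ of $\mathcal K_R$ there is a self-adjoint $a_z\in\mathcal S$, with $\|a_z\|_{\mathcal S}\le R^C$, such that $u_n(z)=\Theta_n(a_z)$ on $\Omega_n(R)$. The families $(\Theta_\infty(a_z))_{z\in U}$ and $(u_\infty(z))_{z\in U}$ have the same finite-dimensional laws.
\end{lem}

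\begin{proof}
Choose a real function $h$ with $h(y)=\frac12\log(R^{2C_1}y)$ for $y\ge R^{-C_2}$ and $\|h\|_{C^{k_0}}\le R^C$. Put
\[a_z=\tr_Dh(y_z)+\tfrac12\big(\mathcal G(z)+\mathcal G(z)^*\big).\]
Lemma \ref{lem:calc} bounds $\|a_z\|_{\mathcal S}$. On $\Omega_n(R)$, Proposition \ref{prop:red}(1) gives
\[u_n(z)=\tr\rho_n(a_z)=\Theta_n(a_z)+(n-1)(a_z)_e.\]

Now fix $R$ and let $n\to\infty$. For $\Re z>0$, the exponent in \eqref{eq:d} is $\Theta_n$ of an element of $\mathcal S$. So $u_n\to u_\infty$ there, in finite-dimensional laws. Since $\Theta_n(a_z)$ is tight, this forces $(a_z)_e=0$ for $\Re z>0$.

The number $(a_z)_e$ equals $\Re\mathcal G(z)_e$ plus the logarithm of the Fuglede--Kadison determinant of $1-\lambda(\mathcal D(z))$. This family is holomorphic and invertible on $U$, so $(a_z)_e$ is harmonic. It therefore vanishes on $U$.

By \eqref{eq:mom}, the harmonic functions $\one_{\Omega_n(R)}u_n$ have bounded expected $L^2(U)$ norm. So their laws are tight for locally uniform convergence. Every limit point agrees in law with $u_\infty$ on $U\cap\{\Re z>0\}$, and hence on $U$ by unique continuation. This identifies the laws of the $\Theta_\infty(a_z)$.
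\end{proof}

\subsection{Proof of Theorem \ref{thm:opt}}
Let $z_*=\delta_0+it$, $r=n^{-b}$ and $R=2r^{-3}$. Take $b$ so small that all the powers $R^C$ below are $O(n^{1/2})$. Fix an integer $J$, and put $\eta_j=r^{2+j/J}$ and $z_j=z_*+\eta_j$ for $0\le j\le J$.

\textbf{1.} Consider the zeta function
\[\mathcal Z(s)=\prod_\gamma\big(1-W_{\delta_0}(\gamma)^2e^{-s\ell(\gamma)}\big)^{-1}\]
of the potential $-2\delta_0\tau-2\psi$, which has pressure zero. It extends meromorphically and without zeros to a neighborhood of $\{\Re s\ge0\}$, and it has a simple pole at $0$ \cite[Chapters 5, 6 and 10]{PP}. Hence $\mu(z)=O(\log n)$ on $\mathcal K_R$, and
\begin{align*}
\sum_\gamma\Re W_{z_i}(\gamma)\Re W_{z_j}(\gamma)&=\tfrac12\log\big|\mathcal Z(\eta_i+\eta_j)\mathcal Z(\eta_i+\eta_j+2it)\big|+O(1)\\
&=\varkappa\Big(2+\frac{\min(i,j)}J\Big)\log\frac1r+O_t(1),
\end{align*}
where $\varkappa=\varkappa(t)\ge\frac12$.

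So the increments from $z_{j-1}$ to $z_j$ of the Poisson sum in \eqref{eq:uinf} have covariance matrix $\sigma_n^2\,\mathrm{Id}+O(1)$, where $\sigma_n^2=2\varkappa J^{-1}\log(1/r)\to\infty$. Their third and fourth cumulants are $O(1)$. Define a random vector $G\in\mathbb R^J$ by
\[G_j=\sigma_n^{-1}\big(\Theta_n(a_{z_j})-\Theta_n(a_{z_{j-1}})-\mu(z_j)+\mu(z_{j-1})\big).\]
By \eqref{eq:mom}, \eqref{eq:uinf} and Lemma \ref{lem:az}, the moments of $G$ of order at most $4$ converge to those of a standard Gaussian vector.

It follows that for any deterministic $x_n\in\mathbb R^J$ and $\eps_n\to0$,
\begin{equation}\label{eq:anti}
\limsup_n\PP(|G-x_n|\le\eps_n)\le32/J.
\end{equation}
Indeed, if $|x_n|^2\ge J/2$, the event implies $\langle G,x_n/|x_n|\rangle^2\ge J/4$, and we use Markov's inequality. Otherwise it implies $|G|^2\le3J/4$. We then use Chebyshev's inequality, since $|G|^2$ has mean $J+o(1)$ and variance $2J+o(1)$.

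\textbf{2.} The same comparison gives $\EE[\one_{\Omega_n(R)}u_n(z)^2]\lesssim(\log n)^2$ on $U$. So a.a.s.\ the event $\Omega_n(R)$ holds and
\begin{equation}\label{eq:L2}
\frac1r\int_{r^3}^{r/4}u_n(z_*+\eta)^2\,d\eta\le(\log n)^3.
\end{equation}
Assume this, and suppose that $d_{\rho_n}$ has no zero in $\{|z-z_*|<r\}$.

By Proposition \ref{prop:red}(1), $u_n\le nR^C\lesssim n^2$ on this disc. By \eqref{eq:L2}, $|u_n|\lesssim(\log n)^{3/2}$ at some point within $r/4$ of $z_*$. The Harnack and Borel--Carath\'eodory inequalities show that a branch of $\log d_{\rho_n}$ is $O(n^2)$ on $\{|z-z_*|\le r/2\}$. Truncating its Taylor series, we get a real polynomial $p$ of degree $\lceil4\log n\rceil$ with
\[u_n(z_*+\eta)=p(\eta)+o(1),\qquad0\le\eta\le r/4.\]

On an interval, the supremum of a polynomial of degree $k$ is at most $k+1$ times its root mean square. With \eqref{eq:L2} and the Markov brothers' inequality, this gives $|p'|\lesssim r^{-1}(\log n)^{9/2}$ on $[r^3,r/4]$. All the $\eta_j$ lie in $[r^3,r^2]$, so $u_n(z_j)-u_n(z_{j-1})=o(1)$.

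Thus $G$ is within $o(1)$ of a deterministic point. By \eqref{eq:anti}, the probability of a zero-free disc is at most $32/J+o(1)$. Since $J$ is arbitrary, Lemma \ref{lem:det} finishes the proof. \qed

\appendix
\section{Moments of traces}\label{app}

We prove Proposition \ref{prop:mom}. The scheme is that of \cite{MPvH}, where the case $p=1$ is treated; see \cite{KT} for related estimates on products.

Let $\mathsf g\ge2$ be the genus of $M$. For a partition $\nu$ of $n$, let $\chi_\nu$ and $d_\nu$ be the character and the dimension of the corresponding representation of $S_n$. Call $\nu$ \emph{$b$-deep} if its first row and its first column both have length at most $n-b$. We use the effective Liebeck--Shalev bound \cite[\S4]{MNP}, in the weakened form
\begin{equation}\label{eq:LS}
\sum_{\nu\ b\text{-deep}}d_\nu^{-2}\le n^{-b},\qquad n\ge Cb^C.
\end{equation}

Write each group element as a shortest word. Then $\Phi_n$ becomes a function of $2\mathsf g$ permutations $A_i,B_i$. It is a linear combination of products of at most four fixed point counts of words of length at most $q$. The coefficients do not depend on $n$ and have total modulus at most $C^q$.

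Let $\EE_0$ be the expectation over independent uniform permutations, and let $\mathsf r=\prod_i[A_i,B_i]$. Since $\delta_e=\frac1{n!}\sum d_\nu\chi_\nu$,
\[\mathcal N_n:=(n!)^{1-2\mathsf g}\sum_{\phi\in\operatorname{Hom}(\Gamma,S_n)}\Phi_n(\phi)=\sum_\nu d_\nu\,\EE_0[\Phi_n\chi_\nu(\mathsf r)].\]
By Hurwitz's formula and \eqref{eq:LS},
\[\mathcal N_n=\Big(\sum_\nu d_\nu^{2-2\mathsf g}\Big)\EE\Phi_n=(2+O(1/n))\,\EE\Phi_n.\]
Also $|\Theta_n(a_i)|\le2n$. So the proposition is trivial for $n\le n_0:=q^{C}$ once $|\EE\Phi_\infty|\le q^C$ is known. We assume $n\ge n_0$, with $C$ a large integer.

\textbf{1. Deep partitions.} Let $H<S_n$ have index $I$. By Frobenius reciprocity, each irreducible summand of $\nu|_H$ has dimension at least $d_\nu/I$. So the commutant of $H$ has a Hilbert--Schmidt orthonormal basis $(e_s)$ with at most $I^2$ elements, each of operator norm at most $(I/d_\nu)^{1/2}$. For $h$ uniform in $H$ and any matrix $Y$, Schur orthogonality gives
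\[\EE[hYh^{-1}]=\sum_s\tr(e_s^*Y)e_s,\qquad\EE[\tr(Yh)h^{-1}]=\sum_se_s^*Ye_s.\]
Let $h,k$ be independent and uniform in $H$, and let $A,B\in S_n$. In the representation $\nu$ we obtain
\[\EE\,[Ah,Bk]=\sum_{s,s'}Ae_sA^{-1}\,e_{s'}^*e_s^*Be_{s'}\,B^{-1}.\]
This has norm at most $I^6d_\nu^{-2}$. Use this bound for two of the commutators in $\mathsf r$. The average of $\chi_\nu(\mathsf r)$ over any product of $2\mathsf g$ left cosets of $H$ then has modulus at most $I^{12}d_\nu^{-3}$.

Each product of fixed point counts in $\Phi_n$ is a sum of at most $n^{4q}$ indicator functions. Each indicator prescribes values of the generators on a set of at most $4q$ points. So it is constant on products of left cosets of the pointwise stabilizer of that set, which has index at most $n^{4q}$. Take $b=60q$. By \eqref{eq:LS}, the $b$-deep partitions contribute at most $C^qn^{52q-b}\le1/n$ to $\mathcal N_n$.

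\textbf{2. The other partitions.} Since $\mathsf r$ is even, a partition and its transpose contribute equally. Suppose $\nu$ has a fixed shape with fewer than $b$ boxes below its first row. Then $d_\nu$ is a polynomial in $n$. By the theory of character polynomials, $\chi_\nu(\pi)$ is a polynomial in the $\fix(\pi^k)$ that does not depend on $n$. It has degree at most $b$ when $\fix(\pi^k)$ is given weight $k$.

So the remaining sum is a linear combination of terms $n^l\,\EE_0\prod_i\fix(w_i)$, where the words $w_i$ have total length at most $L=O(q)$. Sort the trajectories by their pattern of coincidences, as in \cite{Nic}. Each expectation becomes a sum of terms $(n)_v/\prod_{s=1}^{2\mathsf g}(n)_{k_s}$, where $(n)_k$ is the falling factorial and $k_s\le L$.

The remaining sum is thus a polynomial in $n$ divided by $(n)_L^{2\mathsf g}$. By Theorem \ref{thm:poisson} it tends to $2\EE\Phi_\infty$, which bounds the degree of the numerator. Therefore
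\[\mathcal N_n=\frac{P(1/n)}{\prod_{k<L}(1-k/n)^{2\mathsf g}}+O(1/n),\qquad\deg P=O(q),\qquad P(0)=2\EE\Phi_\infty.\]
The denominator is $1+O(q^2/n)$.

\textbf{3. The polynomial method.} Since $|\mathcal N_n|\lesssim n^4$, the polynomial $\tilde P(s)=s^4P(s)$ is $O(1)$ at the points $s=1/n$, $n\ge n_0$. These points are $n_0^{-2}$-dense in $[0,1/n_0]$. On this interval, the Markov brothers' inequality gives $\|\tilde P'\|_\infty\lesssim q^2n_0\|\tilde P\|_\infty$. Hence
\[\|\tilde P\|_\infty\le C+Cq^2n_0^{-1}\|\tilde P\|_\infty,\]
so $\|\tilde P\|_\infty\lesssim1$. Iterating the same inequality bounds the fourth and fifth derivatives of $\tilde P$ by $q^C$. Taylor's formula gives $|P(0)|\le q^C$ and $|P(1/n)-P(0)|\le q^C/n$. Both assertions of the proposition follow. \qed

\end{document}
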